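# Second-order differential equations with fixed critical points: the classification in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Painlevé and Gambier classified the equations y″ = R(t,y,y′) without movable branching. We solve the birational classification problem for equations F(t,y,y′,y″) = 0 of arbitrary degree, and more generally for all algebraic systems of order two. Such a system is a tower of two first-order equations, is linear or abelian, is an inhomogeneous Picard equation, or is birationally equivalent to one of the six Painlevé equations. Equations of higher degree therefore define no new transcendents. Movable essential singularities are allowed throughout.

## 1. Introduction

### The problem and previous results

Painlevé's problem in order two asks for the equations

F(t,y,y′,y″) = 0,  (1)

with F polynomial in y, y′, y″ and analytic in t, whose general solution has no movable branching. The best previous results are the following.

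- Painlevé and Gambier [Pa, Ga] settled degree one in y″.
- After work of Chazy and Bureau, Cosgrove and Scoufis [CS] settled (y″)² = R(t,y,y′). Cosgrove [Co1] settled (y″)^m = R(t,y,y′) for m ≥ 3. Some non-binomial families have also been classified, for example in [Co2].
- Bureau classified quadratic systems in two variables, and Guillot [Gu2] completed his list. Further families of higher degree were constructed in [DF].
- Buium [Bu] treated systems with no movable singularities at all on a projective model.
- Guillot and Rebelo [GR] treated autonomous systems on surfaces; see also [Gu1].
- Okamoto [Ok] attached a rational surface to each Painlevé equation. Sakai [Sa] and Saito–Takebe–Terajima [STT] recovered the equations from surfaces of this kind, assuming that such a surface is given.

To my knowledge, the general problem was open even for degree two in y″. It was not known whether (1) can define a new transcendent.

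### Setting

Let k be a field of meromorphic functions on a disc, containing ℂ and closed under d/dt. Examples are ℂ(t) and the field of all meromorphic functions on the disc. Let K be an algebraic closure of k, with the extended derivation ′. Its field of constants is ℂ.

A *system of order two* is a finitely generated extension L/K of transcendence degree two, with a derivation δ extending ′. An irreducible equation (1) gives L = K(y,y′,y″). A *model* is a smooth projective surface X over K with function field L.

Any finite amount of algebraic data over K is defined over a finite extension of k. That extension embeds over k in the meromorphic functions on a smaller disc Δ. When we add data, we extend the embedding and shrink Δ without comment. A model thus becomes a smooth family of complex surfaces X_t, t ∈ Δ, and δ becomes a meromorphic vector field with δt = 1.

A *bad path* is a non-closed path in an integral curve of δ whose projection to Δ is closed.

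**Definition.** The system has the *Painlevé property* if, over some such disc, some nonempty Zariski open set on which δ is regular contains no bad path.

This asks only that the general solution be single-valued over one small disc. It permits movable essential singularities and natural boundaries.

### Results

**Theorem 1.** A system of order two with the Painlevé property is of one of the following types.

**(A) Tower.** There is a δ-stable intermediate field L₁, of transcendence degree one and algebraically closed in L, such that δ is regular on the smooth projective curves of L₁/K and L/L₁.

**(B) Linear.** L = K(u₁/u₀, u₂/u₀), where δu = Au for a 3×3 matrix A over K.

**(C) Abelian.** L is the function field over K of a complex abelian surface, and δ = ∂_t + r₁V₁ + r₂V₂. Here V₁, V₂ are invariant vector fields and r₁, r₂ ∈ K.

**(D) Picard.** There are s, r ∈ K with s′ ≠ 0 such that L = K(y,Y,δy), Y² = y(y−1)(y−s), and z = ∫_∞^y dy/Y satisfies

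s(1−s) d²z/ds² + (1−2s) dz/ds − z/4 = r.  (2)

**(E) Painlevé.** There is s ∈ K with s′ ≠ 0 such that L = K(w, dw/ds), where w satisfies one of P_I, …, P_VI in the variable s, with constant parameters.

Here d/ds = δ/s′. Conversely, all systems of types (B)–(E) have the Painlevé property.

In type (A), the Fuchs–Poincaré theorem [Ma] applies to both steps. After a finite extension of its base field, each step is a Riccati equation, is a Weierstrass equation (δu)² = a(4u³−g₂u−g₃) with δg_i = 0, or is generated by constants. Not every tower has the Painlevé property, and we do not list those that do.

Type (D) is the inhomogeneous form of Picard's case of P_VI. It is solved by substituting a solution of the linear equation (2) into an elliptic function. Hence:

**Corollary 2.** Suppose an irreducible equation (1) has the Painlevé property. Either its general solution is obtained from linear equations, quadratures, and algebraic, elliptic (possibly of varying modulus) and abelian functions, or the equation is birationally equivalent over K to a Painlevé equation, after a change of independent variable.

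The proof extracts from the Painlevé property two local algebraic conditions, (T1) and (T2) of §2. For systems with no first-order subsystem, these are also sufficient.

**Theorem 3.** Suppose L has no δ-stable intermediate field of transcendence degree one. Then the system has the Painlevé property if and only if (T1) and (T2) hold on every model.

### Method

Hu and Yan [HY] showed that a full family of Laurent solutions amounts to a triangular, time-dependent change of variables that removes a pole of the vector field. We view these changes as blow-ups and apply them to an unknown equation. We find a non-negative integer that drops whenever such a blow-up lowers the pole. On a model minimizing this integer, the remaining polar divisor is negative semidefinite, and surface theory determines the possibilities.

The local arguments use Painlevé's α-method. The idea of studying the polar divisor of a single-valued vector field, and the autonomous form of (T2), come from [GR]. We also use the Camacho–Sad formula [CaS], which we prove in the form needed. We do not use the Painlevé–Gambier classification.

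Standard facts on surfaces can be found in [BHPV, Ha]. They apply over K, which is abstractly isomorphic to ℂ. A *fibration* is a morphism onto a smooth curve with connected fibres.

## 2. Two local conditions

**Lemma 4.**

(i) A locally uniform limit of holomorphic systems without bad paths has no bad path.

(ii) If the Painlevé property holds, then on every model there is no bad path in the open set where δ is regular.

*Proof.* A solution along a compact path depends continuously on the initial point, the path and the vector field. So a bad path persists under small changes of these. This gives (i).

For (ii), there is no bad path outside some proper analytic subset S. Given a bad path, move its initial point so that neither endpoint lies in S. Its integral curve then meets S in a discrete set. Deforming the path within that curve to avoid S gives a contradiction. ∎

Let x, y be étale coordinates on an open subset of a model X. Then

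δ = ∂ + (δx)∂_x + (δy)∂_y,

where ∂ extends ′ and kills x and y. The derivations ∂, ∂_x and ∂_y preserve the local rings.

For a curve C ⊂ X with local equation x, let p_C be the least p ≥ 0 such that x^pδ preserves the local ring O_{X,C}. It depends only on that ring. Put

P = Σ p_C C,  D = P_red,  U = X∖D.

Locally, P is the least effective divisor bounding the poles of δx and δy. So δ is regular on U. The first condition is:

**(T1)** If C = {x = 0} is a component of D and p = p_C, then x^p δx vanishes on C.

Assume (T1). Near a smooth point q of D, with coordinates centred at q and D = {x = 0}, we have

δx = x^{−p} a x,  δy = x^{−p} b.  (3)

Near a *corner* q, where two components cross and D = {xy = 0}, we have

δx = x^{−p}y^{−r} a x,  δy = x^{−p}y^{−r} b y,  p, r ≥ 1.  (4)

In both cases a and b are regular at q. Minimality of p gives b|_{x=0} ≠ 0. In (4) we likewise have a|_{y=0} ≠ 0. At a corner put α = a(q) and β = b(q), which are elements of K. The second condition is:

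**(T2)** At every corner, either α = β = 0, or both are nonzero and α/β is a negative rational number.

**Proposition 5.** The Painlevé property implies (T1) and (T2) on every model.

*Proof.* Suppose (T1) fails. At a general point of C, the integral curve of x^pδ is parametrized by x, and dt/dx vanishes there to order p ≥ 1. So t is (p+1)-to-one on a punctured disc in an integral curve of δ. This gives a bad path.

For (T2), suppose (α,β) ≠ (0,0), and take a general t₀. Substitute

x = εξ,  y = εη,  t = t₀ + ε^{p+r}τ,

and let ε → 0. On ξη ≠ 0 the limit is

dξ/dτ = ξ^{−p}η^{−r} α₀ξ,  dη/dτ = ξ^{−p}η^{−r} β₀η,

where α₀ = α(t₀) and β₀ = β(t₀). It has no bad path by Lemma 4.

Put γ = pα₀ + rβ₀. If γ = 0, then α₀/β₀ = −r/p. Otherwise ξ = (γτ)^i, η = (γτ)^j is a solution, with i = α₀/γ and j = β₀/γ. Hence i and j are integers with pi + rj = 1. Either ij < 0, or, up to symmetry, j = 0 and p = 1.

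We exclude the last case. There β = 0, since t₀ is general. So b = b_n(t)y^n + O(y^{n+1}) + O(x), with n ≥ 1 and b_n(t₀) ≠ 0. Substitute

x = ε^{n+1}ξ,  y = ε + ε^{n+1}η,  t = t₀ + ε^{n+1+r}τ.

On ξ ≠ 0 the limit is dξ/dτ = α₀, dη/dτ = b_n(t₀)/ξ. Its solutions contain a logarithm, contradicting Lemma 4.

Thus α/β takes negative rational values at all general t₀, and so it is a negative rational constant. ∎

**From now on we assume (T1) and (T2) on every model.** The Painlevé property itself is used again only in §5.1.

## 3. Resolution of the movable singularities

Call a model *SNC* if D has simple normal crossings. Blowing up a point of D creates no poles outside the preimage of D. So SNC models exist, and they remain SNC under such blow-ups. Put

M = P − K_X − D,  I(X) = M·P.

Let C be a component of D along which D has simple normal crossings, and let f be a local equation of P. By (T1), fδ induces a derivation of O_C. It is K-linear because f vanishes on C. It equals b∂_y in (3) and by∂_y in (4).

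These derivations form a nonzero section of

T_C ⊗ O_C(P − (D−C)) = O_C(M).

Consequently

M·C = Σ_{q∈C} ord_q(b|_C) ≥ 0.  (5)

So I(X) is a non-negative integer on every SNC model. Call an SNC model *resolved* if it minimizes I.

**Lemma 6.** Let X be resolved, and let π: X′ → X blow up q ∈ D, with exceptional curve E. Then p_E ≥ mult_q P. If equality holds, X′ is resolved.

*Proof.* Put ℓ = mult_q P − p_E and m = mult_q D ∈ {1,2}. Let e = 1 if p_E > 0, and e = 0 otherwise. Then

P′ = π\*P − ℓE,  D′ = π\*D − (m−e)E,  K_{X′} = π\*K_X + E.

Therefore

I(X′) = I(X) − ℓ(ℓ + 1 − m + e).

Suppose ℓ ≥ 1. If e = 1, the last factor is positive because m ≤ 2. If e = 0, it is positive because ℓ = mult_q P ≥ m. Both contradict minimality, so ℓ ≤ 0. If ℓ = 0, then I(X′) = I(X). ∎

Call a smooth point q of D *special* if b(q) = 0 in (3). At such a point write

α = a(q),  b = cx + βy + (terms of order ≥ 2).

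**Proposition 7.** On a resolved model, β ≠ 0 at every corner and every special point. The ratio λ = α/β is rational. It is negative at corners and non-positive at special points.

*Proof.* Blow up a corner and put ρ = y/x. Then

δx = x^{−p−r}ρ^{−r} a x,  δρ = x^{−p−r}ρ^{−r}(b−a)ρ.

If α = β = 0, then p_E < p + r, contrary to Lemma 6. So (T2) gives the assertion for corners.

Now blow up a special point. With ρ = y/x we get

δx = x^{−p} a x,  δρ = x^{−p}(b/x − aρ),  (6)

and b/x − aρ restricts on E to c + (β−α)ρ. Thus p_E ≤ p. By Lemma 6, p_E = p and X′ is resolved.

In the other chart, with ξ = x/y, we have

δξ = (ξy)^{−p}(a − b/y)ξ,  δy = (ξy)^{−p}(b/y)y.

This is a corner with pair (α−β, β). By the first part, β ≠ 0 and (α−β)/β is a negative rational number. So λ is rational and λ < 1. This holds at every special point of every resolved model.

Suppose λ > 0. Then ν = β/α > 1. By (6), the zero of c + (β−α)ρ is a special point of X′, with pair (α, β−α). It has ν−1 > 0 in place of ν, so again ν−1 > 1. Repeating gives ν−j > 1 for all j, which is absurd. ∎

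The iteration just used is the triangular change of variables of [HY]:

y = ρ₁(t)x + … + ρ_{j−1}(t)x^{j−1} + x^jρ.

For p = 1, the number ν is the resonance of the Painlevé test.

**Lemma 8 (Camacho–Sad formula).** On any model, let D₁ be a connected component of D with simple normal crossings. Suppose β ≠ 0 at its special points and αβ ≠ 0 at its corners. Then, for real numbers z_C indexed by the components of D₁,

(Σ z_C C)² = Σ_{special q∈C} λ_q z_C² + Σ_{corners q∈C∩C′} λ_q (z_C + z_{C′}/λ_q)².  (7)

At a corner, C denotes the component {x = 0}.

*Proof.* Fix C and let w = fδ as above. For g ∈ L vanishing to order one along C, define a rational 1-form η_g on C by

η_g(w|_C) = (wg/g)|_C.

It does not depend on f. If x is a local equation of C and g = ux, then η_g = η_x + d log(u|_C). The orders of these local functions u|_C add up to (div g − C)·C = −C².

The residue theorem now gives C² = Σ_q Res_q η_x. We have η_x = a dy/b in (3) and η_x = a dy/(by) in (4). So a special point contributes λ_q to C². A corner contributes λ_q to C², 1/λ_q to C′², and 1 to C·C′. Other points contribute nothing. Summing gives (7). ∎

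By (5), Proposition 7 and Lemma 8, a resolved model has these properties:

**(a)** The intersection form on the components of D is negative semidefinite.

**(b)** M·C ≥ 0 for every component C of D.

## 4. The global structure

Let π: X → X₀ contract a (−1)-curve that is contained in D or disjoint from D. The divisors P, D and M push forward to the corresponding divisors of X₀. The pullback of a component C₀ of D₀ is effective and supported on D, and M₀·C₀ = M·π\*C₀. Hence (a) and (b) persist.

After finitely many contractions we reach a model that satisfies (a), (b) and:

**(c)** No (−1)-curve is contained in D or disjoint from D.

Fix this model. It need not be SNC. Call it *fibred* if it has a fibration with D contained in fibres; D may be empty.

**Proposition 9.** Suppose X is not fibred and D ≠ ∅. Then:

1. O(U) = K.
2. K_X·C = M·C = (P−D)·C = 0 for every component C of D.
3. Each connected component of D is the support of a primitive effective divisor Z with Z·C = 0 for all components C of D.
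4. −K_X is numerically a positive multiple of each such Z.
5. X is rational with K_X² = 0, or is a ℙ¹-bundle over an elliptic curve.

*Proof.* By (a), a divisor supported on D with square zero is orthogonal to every component of D. We use this repeatedly.

(1) Suppose g ∈ O(U) is nonconstant. Its divisor of poles G is supported on D. It is linearly equivalent to the divisor of zeros, with which it shares no component. So G² ≥ 0, and hence G² = 0. Then g is a morphism to ℙ¹ that contracts D. By Stein factorization X is fibred, a contradiction.

(2) Suppose K_X·C < 0 for a component C. Since C² ≤ 0, adjunction and (c) show that C is a smooth rational curve with C² = 0. It is then a fibre of a ruling, and it is orthogonal to all components of D. So X is fibred, a contradiction.

Thus K_X·C ≥ 0 for all C, and

(P−D)·C = M·C + K_X·C ≥ 0.

As P−D is effective and supported on D, its square is non-negative, hence zero. So (P−D)·C = 0, and both non-negative terms on the right vanish.

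(3) Suppose a connected component D₁, with n irreducible components, is negative definite. By (2) it is an ADE configuration of (−2)-curves. So it has simple normal crossings and n−1 corners.

By (5) and (2), D₁ has no special points, and αβ ≠ 0 at its corners. Formula (7) shows that its intersection form has rank at most n−1, a contradiction.

So the form on D₁ is degenerate. For a connected semidefinite configuration, the kernel is spanned by a primitive effective divisor with full support.

(4) The divisors in (3) are nef, have square zero and are mutually orthogonal. By the Hodge index theorem they are numerically proportional. Fix one of them, Z. Its existence shows that X ≠ ℙ².

By (c), Z·E ≥ 1 for every (−1)-curve E. If X is a ℙ¹-bundle with fibre Φ, then Z·Φ ≥ 1, since X is not fibred. So K_X + 2Z is non-negative on every K_X-negative extremal ray. By the cone theorem it is nef. Hence

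K_X² = (K_X + 2Z)² ≥ 0.

Since K_X·Z = Z² = 0, the Hodge index theorem gives K_X ≡ cZ for some c ∈ ℚ.

Suppose c ≥ 0. For small rational ε > 0, the pair (X, εZ) is klt and K_X + εZ is nef. Such a divisor is semiample, by log abundance for surfaces [Fu]. It is numerically (c+ε)Z, so it defines a fibration contracting D. This is excluded, and therefore c < 0.

(5) By (4), X has Kodaira dimension −∞ and K_X² = 0. A surface ruled over a curve of genus g ≥ 1 has K_X² ≤ 8(1−g), with equality only for ℙ¹-bundles. The assertion follows. ∎

## 5. The fibred case and the case without poles

### 5.1. X is fibred

Let g: X → B be the fibration and put L₁ = K(B). The derivation δ is regular on the generic fibre. For u ∈ L₁, the function δu is regular on that complete curve, so it lies in L₁. Thus L₁ is δ-stable.

Now assume the Painlevé property, and suppose δ has a pole at a point of B. The argument for (T1) in Proposition 5 gives a bad path in an arbitrarily small punctured neighbourhood of that point. This path avoids the finitely many sections g(D).

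Away from those sections, g is proper and δ is holomorphic upstairs. So the path lifts to an integral path in U, which is also bad. This contradiction shows that δ is regular on B. The system is of type (A).

### 5.2. D is empty and X is not fibred

This case is essentially due to Buium [Bu]. By (c), X is minimal.

If its Kodaira dimension is −∞, then X = ℙ². The difference δ − ∂_t is a global vector field on ℙ² over K, so it comes from a 3×3 matrix. This is type (B).

Otherwise X is not ruled. The flow of δ identifies all the X_t with one complex surface X₀. Both X and X₀ are defined over a countable subfield K₁ ⊂ K, realized by meromorphic functions on Δ. For all but countably many t, evaluation at t embeds K₁ in ℂ and fixes its constants.

So X and X₀ become isomorphic over an extension of K₁, hence over its algebraic closure. Thus X ≅ X₀ ⊗ K and

δ = ∂_t + V,  V ∈ H⁰(X₀, T_{X₀}) ⊗ K.

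If V = 0, blow up the base points of a pencil on X₀. This gives a fibred model without poles, and §5.1 applies.

If V ≠ 0, then Aut⁰(X₀) has positive dimension. As X₀ is not ruled, this group is an abelian variety, and it acts with finite stabilizers. If it had dimension one, its orbits would give a fibration. So it has dimension two and X₀ is an abelian surface. This is type (C).

## 6. Elliptic ruled surfaces

Assume that Proposition 9 applies and that X is a ℙ¹-bundle over an elliptic curve B. We show that the system is of type (D).

### The surface

The only rational curves on X are the fibres of the ruling. By Proposition 9 and adjunction, D is a disjoint union of smooth elliptic curves.

Let C be one of them. The section of O_C(M) in §3 has no zeros, since M·C = 0. As K_X + C is trivial on C, so is p_C C. Hence the normal bundle of C is torsion.

The surface X has no elliptic fibration. Indeed, its fibres would be orthogonal to K_X, hence to D, and X would be fibred.

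We now use the classification of elliptic ruled surfaces [Ha, V.2]. Since −K_X is nef, no section has negative square. Three possibilities remain.

- X = Sym²B. This has the elliptic fibration {b₁,b₂} ↦ ±(b₁−b₂), so it is excluded.
- X = ℙ(O ⊕ N) with deg N = 0. If N is torsion, there is an elliptic fibration. Otherwise the two standard sections have non-torsion normal bundles, so C is neither of them. They are orthogonal to K_X, so C is disjoint from both. Then N becomes trivial on the finite cover C → B, and so N is torsion. This case is excluded too.
- X is the projectivization of the nonsplit extension of O by O.

So the third possibility holds. The complement of the distinguished section C₀ is the nontrivial 𝔾_a-torsor over B, which is unique up to scaling. It contains no complete curve, because H¹(B,O) injects into H¹ of the structure sheaf of any finite cover. Since C·C₀ = 0, we get D = C₀.

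Write B as Y² = y(y−1)(y−s), with s ∈ K. The torsor U has a fibre coordinate v over B∖{∞}, and the fibre coordinate v + 2Y/y near ∞. The closed forms

θ₁ = dy/Y,  θ₂ = dv + y dy/Y

are regular on U, because y dy/Y − d(2Y/y) is regular at ∞. They form a frame of Ω¹_{U/K}.

### The equation

The Lie derivative acts on forms over K by ℒ_δ(g dh) = δg dh + g d(δh). Since O(U) = K,

ℒ_δθ_i = Σ_j m_{ij}θ_j,  m_{ij} ∈ K.

Choose a K-point o of U over ∞, and put z_i = ∫_o θ_i along the fibres U_t. The function δz_i − Σ m_{ij}z_j has zero differential along the fibres. Hence

δz_i = Σ_j m_{ij}z_j + c_i(t).  (8)

In algebraic coordinates centred at o, the linear part of z_i has coefficients in K. Evaluating (8) at o therefore shows that c_i ∈ K.

Continue (8) along loops in U_t. It follows that both period vectors of (θ₁,θ₂) solve the homogeneous system. They are linearly independent, by Legendre's relation.

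Locally y is a function of (t,z₁) with ∂y/∂z₁ = Y. Also z₂ − v is a function of (t,z₁). So (8) gives

∂_v(δy) = m₁₂Y.

If m₁₂ = 0, then δy ∈ K(B), and δy has no pole along D. But y is a coordinate along D at a general point, so this contradicts b|_D ≠ 0 in (3). Hence m₁₂ ≠ 0 and L = K(y,Y,δy).

If s were constant, the period vectors would be constant, forcing (m_{ij}) = 0. So s′ ≠ 0.

Eliminating z₂ from (8) gives an inhomogeneous second-order linear equation for z₁ over K. Its homogeneous part annihilates both periods of dy/Y. In the variable s it is therefore a multiple of Legendre's operator, and we obtain (2).

## 7. Rational surfaces

Assume that Proposition 9 applies and that X is rational. We show that the system is of type (E).

### 7.1. The anticanonical divisor

Numerical and linear equivalence agree on X. Two connected components of D would support linearly equivalent divisors, contradicting O(U) = K. So D is connected. Let Z be as in Proposition 9. We have h⁰(nZ) = 1 for all n ≥ 0.

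Riemann–Roch gives an effective anticanonical divisor. A multiple of it is linearly equivalent to a multiple of Z, so it is itself a multiple of Z. Since K_X² = 0, there is a (−1)-curve, so the class K_X is primitive. Therefore

|−K_X| = {Z}.

Let ω be a 2-form with divisor −Z. As O(U) = K,

ℒ_δω = hω for some h ∈ K.  (9)

The divisor Z is of *canonical type*: K_X·C = Z·C = 0 for all its components. Being connected and primitive, it has the configuration of a Kodaira fibre [Sa; STT, §1].

**Lemma 10.** Z is not reduced.

*Proof.* Suppose Z = D. By Proposition 9(2), P = pZ for some p ≥ 1. Riemann–Roch gives χ(nZ) = 1 for n ≥ 0. Since h⁰(nZ) = 1 and h²(nZ) = 0, we have h¹(nZ) = 0. The sequence

0 → O((p−1)Z) → O(pZ) → O_Z(pZ) → 0

then shows that H⁰(O_Z(pZ)) = 0. We contradict this.

On the smooth locus of Z, the derivations f^pδ, with f a local equation of Z, form a nonzero section of T_Z ⊗ O(pZ). Pairing it with the residue of ω gives a nonzero section σ of O_Z(pZ) there. It remains to extend σ over the singular points of Z.

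At such a point there are formal coordinates over K in which Z has one of the equations

f = xy,  y²−x³,  y²−x⁴,  x³−y³.

Give x and y positive weights w₁, w₂ such that f has weight one. Put

𝓔 = w₁x∂_x + w₂y∂_y,  𝓗 = f_y∂_x − f_x∂_y,  J = (f_x, f_y).

Then 𝓔f = f, so f ∈ J. Write ω = u dx∧dy/f with u a unit.

Let ∂ differentiate the coefficients of power series, so that ∂f = 0. The vector field W = f^p(δ−∂) is K-linear and regular. By (T1), Wf ∈ (f). Since f_x, f_y is a regular sequence, every vector field killing f is a multiple of 𝓗. Hence

uW = A𝓔 + B𝓗,  A, B ∈ K[[x,y]].

Equation (9) reads div(uW/f^{p+1}) = (hu − ∂u)/f. Multiplying by f^{p+1} gives

𝓔A + (w₁ + w₂ − p − 1)A + 𝓗B ∈ (f^p) ⊂ J.

Also 𝓗B ∈ J. In each of the four cases, the eigenvalues of 𝓔 on K[[x,y]]/J lie between 0 and 2 − 2w₁ − 2w₂. So all eigenvalues of 𝓔 + w₁ + w₂ − p − 1 on this quotient are negative. It follows that A ∈ J.

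Finally, we have the identities

f_x𝓔 = f∂_x − w₂y𝓗,  f_y𝓔 = f∂_y + w₁x𝓗.

Thus uW ≡ B₁𝓗 modulo f, for some power series B₁. The residue of dx∧dy/f pairs with 𝓗 to ±1. So σ = ±B₁f^{−p}, which lies in the completed stalk of O_Z(pZ). Since σ is rational, it is regular by faithful flatness of completion. This is the required contradiction. ∎

The components of Z are linearly independent in Pic X, since a relation would be a multiple of Z. They lie in the orthogonal complement of K_X, which has rank nine. By Lemma 10 and Kodaira's list, Z has one of the eight affine Dynkin types below. The second row gives the associated equation.

| Type R | D₄ | D₅ | D₆, D₇, D₈ | E₆ | E₇ | E₈ |
|---|---|---|---|---|---|---|
| Equation | P_VI | P_V | P_III | P_IV | P_II | P_I |

### 7.2. Identification of the equation

We use the following published description of these surfaces. Parts (i) and (ii) are Sakai's parametrization of their isomorphism classes by periods and one further parameter [Sa]. Part (iii) is Okamoto's construction [Ok]; see [STT, OKSO] for D₇ and D₈.

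**Theorem (Okamoto, Sakai).** For each type R in the table there is a family of pairs (X_R(κ,s), D_R(κ,s)), defined over ℚ. Here κ = (κ₁,…,κ_n) ranges over an affine space, and s over a Zariski open subset of the line. The complements U_R carry a fibrewise symplectic form ω_R, and the following hold.

(i) Every smooth complex projective rational surface whose anticanonical system consists of one divisor, of canonical type R, is isomorphic to a member of the family. The support of that divisor corresponds to D_R.

(ii) Each of the functions 1, κ₁, …, κ_n is a constant linear combination of periods of ω_R over locally constant 2-cycles in U_R.

(iii) The Hamiltonian form of the associated Painlevé equation, with parameters κ and time s, is a regular vector field δ_R on U_R, with δ_R s = 1.

Since K ≅ ℂ, part (i) gives (X,D) ≅ (X_R(κ,s), D_R(κ,s)) with κ_i, s ∈ K. Take ω = ω_R.

**The parameters are constant.** Transport a compact 2-cycle in U_t by the flow of δ for a short time. By (9), its period Π satisfies Π′ = hΠ. By (ii), the same equation holds for 1 and for each κ_i. The first gives h = 0, and then κ_i′ = 0. Thus κ ∈ ℂⁿ.

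**U has no nonzero regular vector field over K.** This is proved in [STT, §2]; we recall the argument, identifying K with ℂ.

If V is such a field, then d(i_Vω) = cω with c constant, because O(U) = K. By (ii), ω has a nonzero period, so c = 0. The components of D are independent in H²(X), and H¹(X) = 0, so H¹(U,ℂ) = 0. By algebraic de Rham theory, i_Vω = dg with g ∈ O(U) = K. Hence V = 0.

**Conclusion.** The ring of functions on an affine chart of U is obtained from the family with fixed κ by base change along s ∈ K. The formula

δ₁(g ⊗ c) = δ_R g ⊗ s′c + g ⊗ c′

defines a regular derivation on U extending ′. The difference δ − δ₁ is a regular vector field over K, so δ = δ₁.

If s′ = 0, then X is defined over ℂ and δ = ∂_t has no poles, contrary to D ≠ ∅. So s′ ≠ 0, and δ/s′ is the Painlevé Hamiltonian system.

The Hamiltonians are quadratic in the momentum, so the momentum is rational in the position and its derivative. Eliminating it gives the scalar Painlevé equation, up to the standard Möbius change of the unknown and algebraic change of s. These changes are defined over K. The system is of type (E).

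## 8. Proofs of the theorems

**Theorem 1.** Proposition 5 gives (T1) and (T2), and §§3–4 give a model satisfying (a)–(c). If it is fibred or has no poles, §5 gives type (A), (B) or (C). Otherwise Proposition 9 applies, and §§6–7 give type (D) or (E).

Conversely, take a system of type (B)–(E). Choose a disc on which all coefficients are holomorphic and, in types (D) and (E), s avoids the fixed singular values. The general solution is meromorphic on that whole disc. This is clear from the explicit solutions in types (B)–(D). In type (E) it is the Painlevé property of P_I–P_VI [GLS]. So there is no bad path. ∎

**Theorem 3.** Necessity is Proposition 5. Suppose (T1) and (T2) hold on every model. The first paragraph of §5.1 does not use the Painlevé property, and it shows that a fibred model yields a δ-stable intermediate field of transcendence degree one. So no model is fibred. The remaining arguments use only (T1) and (T2), and they give one of the types (B)–(E). These have the Painlevé property. ∎

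## References

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[Bu] A. Buium, *Differential Function Fields and Moduli of Algebraic Varieties*, Lecture Notes in Math. 1226, Springer, 1986.

[CaS] C. Camacho, P. Sad, Invariant varieties through singularities of holomorphic vector fields, *Ann. of Math.* 115 (1982), 579–595.

[Co1] C. M. Cosgrove, All binomial-type Painlevé equations of the second order and degree three or higher, *Stud. Appl. Math.* 90 (1993), 119–187.

[Co2] C. M. Cosgrove, Painlevé classification problems featuring essential singularities, *Stud. Appl. Math.* 98 (1997), 355–433.

[CS] C. M. Cosgrove, G. Scoufis, Painlevé classification of a class of differential equations of the second order and second degree, *Stud. Appl. Math.* 88 (1993), 25–87.

[DF] M. Dell'Atti, G. Filipuk, Generalisation of Bureau–Guillot systems with Painlevé transcendents in the coefficients, arXiv:2601.16270.

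[Fu] T. Fujita, Fractionally logarithmic canonical rings of algebraic surfaces, *J. Fac. Sci. Univ. Tokyo* 30 (1984), 685–696.

[Ga] B. Gambier, Sur les équations différentielles du second ordre et du premier degré dont l'intégrale générale est à points critiques fixes, *Acta Math.* 33 (1910), 1–55.

[GLS] V. Gromak, I. Laine, S. Shimomura, *Painlevé Differential Equations in the Complex Plane*, de Gruyter, 2002.

[GR] A. Guillot, J. Rebelo, Semicomplete meromorphic vector fields on complex surfaces, *J. Reine Angew. Math.* 667 (2012), 27–65.

[Gu1] A. Guillot, Meromorphic vector fields with single-valued solutions on complex surfaces, *Adv. Math.* 354 (2019), 106742.

[Gu2] A. Guillot, On Bureau's classification of quadratic differential equations in two variables free of movable critical points, arXiv:2407.03209.

[Ha] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[HY] J. Hu, M. Yan, Painlevé test and the resolution of singularities for integrable equations, arXiv:1304.7982.

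[Ma] M. Matsuda, *First Order Algebraic Differential Equations*, Lecture Notes in Math. 804, Springer, 1980.

[Ok] K. Okamoto, Sur les feuilletages associés aux équations du second ordre à points critiques fixes de P. Painlevé, *Japan. J. Math.* 5 (1979), 1–79.

[OKSO] Y. Ohyama, H. Kawamuko, H. Sakai, K. Okamoto, Studies on the Painlevé equations V, *J. Math. Sci. Univ. Tokyo* 13 (2006), 145–204.

[Pa] P. Painlevé, Sur les équations différentielles du second ordre et d'ordre supérieur dont l'intégrale générale est uniforme, *Acta Math.* 25 (1902), 1–85.

[Sa] H. Sakai, Rational surfaces associated with affine root systems and geometry of the Painlevé equations, *Comm. Math. Phys.* 220 (2001), 165–229.

[STT] M.-H. Saito, T. Takebe, H. Terajima, Deformation of Okamoto–Painlevé pairs and Painlevé equations, *J. Algebraic Geom.* 11 (2002), 311–362.
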